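\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Corr}{\mathrm{Corr}}

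\begin{document}

\title[Foliations and correspondences between Shimura varieties]{Foliations and correspondences between unitary Shimura varieties of different signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura variety, foliation, algebraic correspondence}
\subjclass[2020]{11G18, 14G35, 14C15}

\begin{abstract}
We determine, for every CM field, the quotients of unitary Shimura varieties in characteristic $p$ by the $V$-foliations of Goren and de Shalit. Varieties of different signatures turn out to have the same quotient. This yields an action of an affine symmetric group by purely inseparable birational maps which permute the signatures, and we prove a converse for compact varieties of higher rank. The quotients belong to a family of smooth correspondences which satisfy the relations of $\mathfrak{sl}_2$ and, at split primes, those of a loop algebra. It follows that permuting the signature does not change the Chow groups or the motive, once $p$ is inverted. We also prove that the Ekedahl--Oort stratum singled out by Goren and de Shalit is an integral variety, as they expected.
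\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $p$-foliation on a smooth variety $S$ in characteristic $p$ is a sub-bundle of the tangent bundle which is stable under brackets and $p$-th powers. It has a quotient, a smooth variety receiving a purely inseparable map from $S$. When $S$ is a moduli space, one would like to know what the quotient classifies.

Goren and de Shalit \cite{GdS} studied such foliations on Hilbert modular varieties and on unitary Shimura varieties. In the Hilbert case they identified certain quotients with components of varieties with parahoric level at $p$. They had done the same in \cite{dSG} for the unitary group of a quadratic imaginary field. For a general CM field they left two questions open: to describe the quotient by their $V$-foliation, and to decide whether a certain Ekedahl--Oort stratum is an integral variety. They also suggested that their foliations might be part of a wider theory.

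Our main observation is that the quotient links two \emph{different} Shimura varieties. Let $K$ be a CM field with totally real subfield $L$, and fix a hermitian space of rank $d$ over the finite ad\`eles of $K$. For each signature $r=(r_\tau)$ compatible with it, indexed by the embeddings $\tau$ of $K$, let $M_r$ be the fiber of the Shimura variety at a good prime $p$. Frobenius $\phi$ permutes the embeddings. A set $\Sigma$ of pairs $\{\tau,\bar\tau\}$ determines a blow-up $M_r^\Sigma$ of $M_r$, and a $V$-foliation $\sF^\Sigma$ on it. Our results on these foliations are the following.

\begin{itemize}
\item The quotient $M_r^\Sigma/\sF^\Sigma$ classifies abelian schemes equipped with subgroup schemes of $\alpha_p$-type (Theorem \ref{thm:quotient}). There is no restriction on $K$, $r$, $\Sigma$ or the splitting of $p$.
\item For every $\Sigma$, an explicit Ekedahl--Oort stratum is an integral variety. When $\Sigma$ contains all the pairs, it is the stratum proposed in \cite{GdS} (Theorem \ref{thm:integral}).
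\item Suppose that $\tau$ lies over a prime $\fp$ of $L$ of degree $f>1$, and let $s_\tau r$ be obtained by interchanging $r_{\phi^{-1}\tau}$ and $r_\tau$. Then \emph{the quotients attached to $r$ and to $s_\tau r$ are isomorphic}, for $\Sigma=\{\{\tau,\bar\tau\}\}$. The resulting purely inseparable birational maps generate an action of the affine symmetric group on $f$ letters (Theorem \ref{thm:plectic}).
\item Conversely, for compact varieties of higher rank with $d\ge3$, a dominant rational map forces the indefinite signatures to agree up to permutations within the Frobenius orbits and an automorphism of $K$ (Theorem \ref{thm:rigid}).
\end{itemize}

Subgroups of $\alpha_p$-type of other orders give smooth correspondences between varieties $M_r$ of different dimensions. Let $E_\tau$ be the one which moves one unit of signature from $\phi^{-1}\tau$ to $\tau$. Our results on these correspondences are the following.

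\begin{itemize}
\item On $M_r$ there is an identity of algebraic cycles
\[
[E_\tau,E_{\bar\tau}]=(-1)^{a+b-1}\,p^{d-1}\,(b-a),\qquad (a,b)=(r_{\phi^{-1}\tau},r_\tau).
\]
If $\fp$ splits in $K$, the $E_\tau$ generate an action of the loop algebra $\mathfrak{sl}_f(\Q[t,t^{-1}])$ on $\coprod_rM_r$ by correspondences. The quotient by the foliation at $\tau$ is, up to a Frobenius twist and a scalar, a divided power of a Chevalley generator (Theorem \ref{thm:loop}).
\item There is an invertible correspondence between $M_r$ and $M_{s_\tau r}$ with coefficients in $\Z[1/p]$. Moreover, $M_r$ is a direct factor of the varieties of more balanced signature, once $p\cdot d!$ is inverted. No genericity condition on Hecke eigenvalues is involved.
\item In characteristic $0$ this gives a Jacquet--Langlands transfer for the cohomology of unitary Shimura varieties, torsion included (Corollary \ref{cor:char0}).
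\end{itemize}

Isogenies which change the signature were introduced by Helm \cite{He}, and developed by Tian and Xiao \cite{TX} and by Helm, Tian and Xiao \cite{HTX}. Xiao and Zhu \cite{XZ} constructed such ``exotic'' correspondences in great generality, between perfect schemes. We compare our results with these works in \S\ref{sss:prev1} and \S\ref{sss:prev2}.

Two limitations should be stated. The first question of \cite{GdS} asked for a component of a Rapoport--Zink model. Our answer is a different moduli space, and we do not decide when it is also such a component. Also, the theorems which change the signature say nothing at primes of $L$ of degree $1$.

Section 2 sets up the varieties and the foliations. Section 3 treats the two questions of \cite{GdS}. Section 4 is about changing the signature, and Section 5 about the algebra of correspondences.

\subsubsection{Notation}
\begin{itemize}
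\item We put $k=\bar{\mathbb F}_p$, and write $\phi$ for its Frobenius automorphism. Varieties need not be connected.
\item For a vector bundle $\mathcal E$ on a $k$-scheme, $\mathcal E^{(p)}$ is its pull-back by the absolute Frobenius. It has a canonical connection, for which the sections $1\otimes e$ are horizontal.
\item For $T\to S$, the relative Frobenius is $\Fr_{T/S}$. When $S=\mathrm{Spec}(k)$ its target is denoted $T^{(p)}$.
\item If $\cO_K$ acts on an abelian scheme or on a finite group scheme, $a\in\cO_K$ acts on its dual through the transpose of $\bar a$.
\item The Dieudonn\'e module of an abelian variety $A/k$ is $H^1_{\rm cris}(A/W(k))$.
\end{itemize}

\section{Unitary Shimura varieties and their $V$-foliations}

\subsection{The moduli schemes}

\subsubsection{Signatures}
Let $\sI=\Hom(K,\bar\Q)$, and let $\sI^+$ be the set of pairs $\{\tau,\bar\tau\}$. A \emph{signature} is a function $r:\sI\to\{0,\dots,d\}$ with $r_\tau+r_{\bar\tau}=d$. Fix a skew-hermitian space $\mathsf W$ of dimension $d$ over $K$. Let $\sR$ be the set of signatures of the spaces which are isomorphic to $\mathsf W$ at every finite place. By Landherr's theorem, $\sR$ is defined by prescribing the parity of the sum of the $r_\tau$ over a CM type.

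Let $\sigma,\tau\in\sI$ have different restrictions to $L$. To \emph{move $m$ units from $\sigma$ to $\tau$} is to replace $(r_\sigma,r_\tau,r_{\bar\sigma},r_{\bar\tau})$ by $(r_\sigma-m,r_\tau+m,r_{\bar\sigma}+m,r_{\bar\tau}-m)$. This preserves $\sR$ as long as the values stay in $[0,d]$.

Fix a level $U\subset GU(\mathsf W)(\mathbb A_f)$ contained in a principal congruence subgroup of level $N\ge3$. Fix a \emph{good} prime $p$. This means that $p\nmid N$, that $p$ is unramified in $K$, and that $U=U_pU^p$ with $U_p$ the stabilizer of a self-dual lattice. An embedding $\bar\Q\to\bar\Q_p$ identifies $\sI$ with $\Hom(\cO_K,k)$. The orbits of $\phi$ on it are the sets $\sI_\fP$ attached to the primes $\fP\mid p$ of $K$.

For $r\in\sR$ let $M_r$ be the $k$-scheme classifying tuples $(A,\iota,\lambda,\eta)$ up to prime-to-$p$ isogeny, as in \cite[\S5]{Ko}. Here $A$ is an abelian scheme, $\iota$ is an $\cO_K$-action of signature $r$, $\lambda$ is a compatible prime-to-$p$ polarization, and $\eta$ is a $U^p$-level structure modelled on $\mathsf W\otimes\mathbb A_f^p$. Only the condition on $\iota$ depends on $r$. We denote the tuple by $A$. The scheme $M_r$ is smooth and quasi-projective, of dimension
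\[
n_r=\sum_{\{\tau,\bar\tau\}\in\sI^+}r_\tau r_{\bar\tau}.
\]

\medskip
\textbf{Convention.} Unless stated otherwise, $\sigma$ stands for $\phi^{-1}\tau$.

\subsubsection{De Rham cohomology}
Let $\cH_\tau$ be the $\tau$-part of $H^1_{dR}$ of the universal abelian scheme, with its Gauss--Manin connection $\nabla$. Let $\cP_\tau\subset\cH_\tau$ be the Hodge bundle, of rank $r_\tau$, and put $\cQ_\tau=\cH_\tau/\cP_\tau$. Frobenius and Verschiebung give an exact sequence
\begin{equation}\label{eq:conj}
0\to\cQ_\sigma^{(p)}\xrightarrow{F}\cH_\tau\xrightarrow{V}\cP_\sigma^{(p)}\to0
\end{equation}
of bundles with connection. The polarization identifies $\cQ_\tau$ with $\cP_{\bar\tau}^\vee$ and makes $F$ and $V$ adjoint. For any choice of one $\tau$ in each pair, $\nabla$ induces the Kodaira--Spencer isomorphism \cite[\S4.1.2]{GdS}
\begin{equation}\label{eq:KS}
\mathrm{KS}:\mathcal T_{M_r}\simeq\bigoplus_{\{\tau,\bar\tau\}}\Hom(\cP_\tau,\cQ_\tau).
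\end{equation}

\subsection{The foliations}\label{ss:fol}

Let $\Sigma\subset\sI^+$. In each pair in $\Sigma$ choose $\tau$ with $r_\sigma\le r_\tau$, and write $\tau\in\Sigma$ for these choices. The scheme $M_r^\Sigma$ of \cite[\S4.5]{GdS} classifies a point of $M_r$ together with sub-bundles $\cN_\tau\subset\cP_\tau$ of rank $r_\tau-r_\sigma$ killed by $V$, for $\tau\in\Sigma$. It is smooth. The map $M_r^\Sigma\to M_r$ is an isomorphism over the open set where each kernel $\cP_\tau[V]$ has rank exactly $r_\tau-r_\sigma$, and this set contains the dense $\mu$-ordinary locus $M_r^{\rm ord}$. The $V$-foliation is
\begin{equation}\label{eq:fol}
\sF^\Sigma=\{\xi\in\mathcal T_{M_r^\Sigma}\mid\nabla_\xi\,\cN_\tau\subset\cN_\tau\text{ for all }\tau\in\Sigma\}.
\end{equation}
It is a smooth $p$-foliation, of rank $\sum_{\tau\in\Sigma}r_\sigma r_{\bar\tau}+\sum_{\{\tau,\bar\tau\}\notin\Sigma}r_\tau r_{\bar\tau}$.

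We use Ekedahl's theorem (\cite{Ek}, \cite[Theorem 2.2.1]{GdS}) in the following form. Let $S\xrightarrow{\rho}T\to S^{(p)}$ be a factorization of $\Fr_{S/k}$ into homeomorphisms, with $S$ and $T$ smooth. Then $\ker d\rho$ is a smooth $p$-foliation, and $T$ is the quotient of $S$ by it.

\section{The quotient by a $V$-foliation}

\subsection{Subgroup schemes of $\alpha_p$-type}

\subsubsection{Generalities}
Over a $k$-scheme, the functor $H\mapsto(\omega_H,\ V:\omega_H\to\omega_H^{(p)})$ is an anti-equivalence from finite locally free commutative group schemes killed by Frobenius to vector bundles with such a map \cite[\S2]{dJ}. We call $H$ an \emph{$\alpha$-group} if moreover $V=0$. It is then the kernel of Frobenius on a vector group, and its Cartier dual $H^D$ is the $\alpha$-group attached to $\omega_H^\vee$. An $\alpha$-group with $\cO_K$-action has \emph{type $\sigma$} and \emph{length $m$} if $\omega_H$ has rank $m$ and $\cO_K$ acts on it through $\sigma$. In that case $H^D$ has type $\bar\sigma$.

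Let $B\to A$ be an isogeny whose kernel $H$ is an $\alpha$-group. The complex $\omega_A\to\omega_B$ is the co-Lie complex of $H$. Computing the latter from the vector group instead, we get an exact sequence
\begin{equation}\label{eq:colie}
0\to\omega_H^{(p)}\to\omega_A\to\omega_B\to\omega_H\to0 .
\end{equation}
If $H$ has type $\sigma$, the outer terms have types $\tau$ and $\sigma$. So $\omega_A\to\omega_B$ is an isomorphism on all the other components.

\subsubsection{The schemes $Y_{\tau,m}$}
\begin{defn}
Let $Y_{\tau,m}(r)$ classify pairs $(A,H)$, where $A$ is a point of $M_r$ and $H\subset A$ is an $\cO_K$-stable $\alpha$-subgroup of type $\sigma$ and length $m$.
\end{defn}

To give $H$ is to give a quotient bundle $\cP_\sigma\to\cL=\omega_H$ of rank $m$ such that
\begin{equation}\label{eq:Y}
\cP_\tau\xrightarrow{V}\cP_\sigma^{(p)}\to\cL^{(p)}
\end{equation}
vanishes. So $Y_{\tau,m}(r)$ is the zero scheme of a section of a vector bundle on a Grassmann bundle over $M_r$. By duality, $Y_{\bar\tau,m}(r)$ classifies sub-bundles $\cS\subset\cQ_\sigma$ of rank $m$ such that
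\begin{equation}\label{eq:Ydual}
\cS^{(p)}\xrightarrow{F}\cH_\tau\to\cQ_\tau
\end{equation}
vanishes.

\begin{lem}\label{lem:smooth}
The section \eqref{eq:Y} is transversal to the zero section. Hence $Y_{\tau,m}(r)$ is smooth, of pure dimension $n_r+m(r_\sigma-r_\tau-m)$. More generally, a fiber product over $M_r$ of such schemes, taken for embeddings in distinct pairs, is smooth of the expected dimension.
\end{lem}

\begin{proof}
Replacing each $\tau$ by $\bar\tau$, we may use the description \eqref{eq:Ydual}. Take a $k$-point $(x,(\cS_\tau))$ of the fiber product. Trivialize the bundles $\cQ_\sigma$ near $x$, and extend each $\cS_\tau$ to a constant sub-bundle. By \eqref{eq:conj}, the sub-bundle $\cN_\tau=F(\cS_\tau^{(p)})$ of $\cH_\tau$ is spanned by horizontal sections. Its fiber at $x$ lies in $\cP_{\tau,x}$. The derivative of $\cN_\tau\to\cQ_\tau$ at $x$ in a direction $\xi$ is therefore the restriction of $-\mathrm{KS}(\xi)_\tau$ to $\cN_{\tau,x}$. By \eqref{eq:KS}, these derivatives fill out $\bigoplus_\tau\Hom(\cN_{\tau,x},\cQ_{\tau,x})$.
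\end{proof}

\subsection{The quotient}

With the representatives $\tau\in\Sigma$ of \S\ref{ss:fol}, let $Y^\Sigma_r$ be the fiber product over $M_r$ of the schemes $Y_{\bar\tau,\,r_\tau-r_\sigma}(r)$. It is smooth of dimension $n_r$, by Lemma \ref{lem:smooth}.

\begin{thm}\label{thm:quotient}
The rule $\cN_\tau=F(\cS_\tau^{(p)})$ defines a universal homeomorphism $\pi:Y_r^\Sigma\to M_r^\Sigma$. The Frobenius of $M_r^\Sigma$ factors as
\[
M_r^\Sigma\xrightarrow{\ \rho\ }(Y_r^\Sigma)^{(p)}\xrightarrow{\ \pi^{(p)}\ }(M_r^\Sigma)^{(p)},
\]
and $\rho$ identifies $(Y_r^\Sigma)^{(p)}$ with $M_r^\Sigma/\sF^\Sigma$.
\end{thm}

\begin{proof}
Drop the index $r$. Let $G$ be the fiber product over $M$ of the Grassmannians of sub-bundles of rank $r_\tau-r_\sigma$ in $\cQ_\sigma$, for $\tau\in\Sigma$. Let $G'$ be the same product for the bundles $\cQ_\sigma^{(p)}$. By \eqref{eq:conj}, a sub-bundle of $\cH_\tau$ killed by $V$ is a sub-bundle of $\cQ_\sigma^{(p)}$. So $M^\Sigma$ is the closed subscheme of $G'$ on which the maps $\cN_\tau\to\cQ_\tau$ vanish. Comparing with \eqref{eq:Ydual}, we see that $Y^\Sigma$ is the scheme-theoretic preimage of $M^\Sigma$ under $\Fr_{G/M}:G\to G'$. This gives $\pi$.

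We have $G'=G^{(p)}\times_{M^{(p)}}M$. Let $q:G'\to G^{(p)}$ be the projection. After trivializing the $\cQ_\sigma$ locally we can write $G=M\times Gr$, and then
\[
\Fr_{G/M}=1\times\Fr_{Gr/k},\qquad q=\Fr_{M/k}\times1 .
\]
Thus $\Fr_{G/M}^{(p)}\circ q=\Fr_{G'/k}$. It follows that $q$ carries $M^\Sigma$ into $(Y^\Sigma)^{(p)}$. Let $\rho$ be its restriction.

A tangent vector to $M^\Sigma$ is killed by $d\rho$ if and only if its component along $Gr^{(p)}$ is zero. This component is the derivative of the $\cN_\tau$ with respect to the bases $F(1\otimes e)$ of $F(\cQ_\sigma^{(p)})$, and these bases are horizontal. By \eqref{eq:fol}, $\ker d\rho=\sF^\Sigma$. Since $Y^\Sigma$ is smooth, Ekedahl's theorem finishes the proof.
\end{proof}

\subsection{Integral varieties}

We follow the conventions of \cite[\S4.4.3]{GdS}. The Ekedahl--Oort strata $M_{r,w}$ are smooth, and are indexed by families of shuffles $w=(w_\tau)$. Their dimension is $\sum_{\{\tau,\bar\tau\}}\ell(w_\tau)$. At a $k$-point of $M_{r,w}$ the space $N=H^1_{dR}$ has a basis $e_{\tau,j}$, $1\le j\le d$, with the following properties.
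\begin{itemize}
\item $Fe_{\tau,j}$ is $0$ if $w_\tau(j)\le r_\tau$, and is $e_{\phi\tau,\,w_\tau(j)-r_\tau}$ otherwise.
\item $Ve_{\tau,j}$ is $0$ if $j\le d-r_\sigma$, and is $e_{\sigma,i}$ if $j=d-r_\sigma+w_\sigma(i)$.
\end{itemize}
The Hodge subspace is $\ker F$. The longest shuffle $w_\tau^{\rm ord}$ has length $r_\tau r_{\bar\tau}$. When $m=r_\tau-r_\sigma\ge0$, the shuffle $w_\tau^{\rm fol}$ fixes $1,\dots,m$ and sends $m+1,\dots,d-r_\sigma$ to $r_\tau+1,\dots,d$. Its length is $r_\sigma r_{\bar\tau}$.

\begin{thm}\label{thm:integral}
Let $w_\tau=w_\tau^{\rm fol}$ for $\tau\in\Sigma$, and $w_\tau=w_\tau^{\rm ord}$ for the pairs outside $\Sigma$. Then $M_r^\Sigma\to M_r$ is an isomorphism near $M_{r,w}$, and the tangent bundle of $M_{r,w}$ is the restriction of $\sF^\Sigma$. In particular, for $\Sigma=\sI^+$ the stratum $M_\Sigma^{\rm fol}$ of \cite{GdS} is an integral variety.
\end{thm}

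\begin{proof}
Fix $\tau\in\Sigma$ and put $m=r_\tau-r_\sigma$. At a point of the stratum, $\cP_\tau[V]$ is spanned by $e_{\tau,1},\dots,e_{\tau,m}$. This proves the first assertion. The dimension of the stratum equals the rank of $\sF^\Sigma$. By \eqref{eq:fol}, it remains to show that $\cN_\tau=\cP_\tau[V]$ is horizontal along the stratum.

The subspaces of $N$ obtained from $0$ and $N$ by applying $F$ and $V^{-1}$ repeatedly form the \emph{canonical filtration}. If $N'\subset N''$ are consecutive members, then $N''/N'\to FN''/FN'$ is either zero or bijective (\cite[\S2]{Oo}, \cite[\S4]{Mo}). By the formulas above, the $\tau$-part of each member is spanned by an initial segment of the $e_{\tau,j}$.

We claim that $\cN_\tau$ is the $\tau$-part of a member. If $m=0$ or $r_\tau=d$, the member $0$ or $\ker V$ will do. Otherwise $Fe_{\tau,j}=0$ for $j\le m$, while $Fe_{\tau,m+1}\ne0$. Let $N'$ be the largest member with $\dim N'_\tau\le m$, and let $N''$ be the next one. Suppose that $\dim N'_\tau<m$. Then $e_{\tau,m}$ shows that $N''/N'\to FN''/FN'$ is not injective. Since $FN'_\tau=0$, the vector $e_{\tau,m+1}$ shows that it is not zero. This contradiction proves the claim.

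Along the stratum, each word in $F$ and $V^{-1}$ yields a subspace of constant dimension. So the canonical filtration is a filtration by sub-bundles. Each of them has the form $F(\mathcal E^{(p)})$ or $V^{-1}(\mathcal E^{(p)})$ for a sub-bundle $\mathcal E$, and is therefore horizontal.
\end{proof}

\section{Changing the signature}

\subsection{Modification along an $\alpha$-subgroup}

\subsubsection{Previous results}\label{sss:prev1}
For $d=2$, Helm \cite{He} used isogenies to describe strata of a unitary Shimura variety as projective bundles over varieties of other signatures. Tian and Xiao \cite{TX} extended this to quaternionic Shimura varieties. They also found purely inseparable ``link morphisms'' which move a definite place past an indefinite one. The case $d=2$ of Theorem \ref{thm:plectic} is essentially their construction. When two different indefinite signatures are interchanged the map is only rational, and the blow-ups of \cite{GdS} are what resolves it.

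\subsubsection{Construction}
Call $\tau$ \emph{movable} if the prime of $L$ below it has degree greater than $1$. Then $\sigma,\tau,\bar\sigma,\bar\tau$ are distinct, and $\phi\tau\notin\{\tau,\bar\tau\}$.

\begin{prop}\label{prop:modify}
Let $\tau$ be movable, and let $r'$ be obtained from $r$ by moving $m$ units from $\sigma$ to $\tau$. If $r'$ is not a signature, $Y_{\tau,m}(r)$ is empty. Otherwise there is an isomorphism
\[
Y_{\tau,m}(r)\simeq Y_{\bar\tau,m}(r'),\qquad(A,H)\mapsto(A\star H,H'),
\]
whose inverse is given by the same construction for $\bar\tau$. The Hodge bundles $\cP'$ of $A\star H$ lie in exact sequences, compatible with $V$,
\begin{equation}\label{eq:newP}
0\to\cP'_\sigma\to\cP_\sigma\to\cL\to0,\qquad0\to\cL^{(p)}\to\cP'_\tau\to\cP_\tau\to0,
\end{equation}
where $\cL=\omega_H$.
\end{prop}

\begin{proof}
Since we work up to prime-to-$p$ isogeny, $\lambda$ identifies $A$ with its dual. Let $B$ be the dual of $A/H$, and let $v:B\to A$ be dual to $A\to A/H$. The kernel of $v$ is $H^D$, of type $\bar\sigma$. By \eqref{eq:colie}, $v^*:\omega_A\to\omega_B$ is an isomorphism on the components $\sigma$ and $\tau$. These are the only components which occur in \eqref{eq:Y}. So $H$ lifts uniquely to an $\alpha$-subgroup $\tilde H\subset B$ of type $\sigma$.

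The polarization $v^*\lambda$ is the composite $B\to A\to A/H$, and its kernel is $\tilde H\times H^D$. Its commutator pairing restricts to an $\cO_K$-linear map $\tilde H\to\tilde H^D$, which is zero because the two types differ. So $v^*\lambda$ descends to a prime-to-$p$ polarization of $A\star H:=B/\tilde H$. We transport $\iota$ and $\eta$ along the isogenies, and let $H'$ be the image of $H^D$. Applying \eqref{eq:colie} to $v$ and to $B\to B/\tilde H$, we obtain \eqref{eq:newP} and find that $A\star H$ has signature $r'$.

The quotient of $A\star H$ by $H'$ is $B/\ker(v^*\lambda)$, the dual of $B$. So the construction applied to $(A\star H,H')$ produces the same $B$ with the same two subgroups, and returns $(A,H)$.
\end{proof}

\subsubsection{Dieudonn\'e modules}\label{sss:dieu}
Let $A$ be a $k$-point of $M_r$, with Dieudonn\'e module $D=\bigoplus D_\tau$. By \eqref{eq:conj}, the cokernel of $V:\cP_\tau\to\cP_\sigma^{(p)}$ is $D_\tau/(FD_\sigma+VD_{\phi\tau})$. So the $\alpha$-subgroups of type $\sigma$ and length $m$ correspond to the lattices
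\[
FD_\sigma+VD_{\phi\tau}\subset D'_\tau\subset D_\tau
\]
of colength $m$ in $D_\tau$. The Dieudonn\'e module of $A\star H$ is obtained by replacing $D_\tau$ by $D'_\tau$, and $D_{\bar\tau}$ by the dual lattice of $D'_\tau$. The other components do not change.

\subsection{The action of the affine symmetric group}

For movable $\tau$, let $s_\tau r$ be obtained by interchanging $r_\sigma$ with $r_\tau$, and $r_{\bar\sigma}$ with $r_{\bar\tau}$. The pairs $\{\tau,\bar\tau\}$ above a prime $\fp$ of $L$ of degree $f>1$ form a cycle of length $f$ under $\phi$. Let $\mathcal W_\fp$ be the Coxeter group of type $\tilde A_{f-1}$ with one generator $s_\tau=s_{\bar\tau}$ for each pair. It is the subgroup of elements of degree $0$ in $\Z^f\rtimes\mathfrak S_f$, an unramified local form of the plectic group of Nekov\'a\v r and Scholl \cite{NS}.

\begin{thm}\label{thm:plectic}
(i) Let $\tau$ be movable and $\Sigma=\{\{\tau,\bar\tau\}\}$. There is an isomorphism
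\[
M_r^\Sigma/\sF^\Sigma\ \simeq\ M_{s_\tau r}^\Sigma/\sF^\Sigma .
\]

(ii) It induces an isomorphism between the perfections of $M_r^{\rm ord}$ and $M_{s_\tau r}^{\rm ord}$. These isomorphisms define an action of $\mathcal W_\fp$ on the perfection of $\coprod_{r\in\sR}M_r^{\rm ord}$.

(iii) All these maps commute with the prime-to-$p$ Hecke correspondences.
\end{thm}

\begin{proof}
Choose $\tau$ in its pair so that $m=r_\sigma-r_\tau\ge0$. Then $Y_r^\Sigma=Y_{\tau,m}(r)$ and $Y^\Sigma_{s_\tau r}=Y_{\bar\tau,m}(s_\tau r)$. So (i) follows from Theorem \ref{thm:quotient} and Proposition \ref{prop:modify}. Part (iii) holds because the constructions only involve $p$-power isogenies.

By \cite[\S4.1.3]{GdS}, a $k$-point is $\mu$-ordinary if and only if its Dieudonn\'e module has a basis $e_{i,j}$ ($i\in\sI$, $1\le j\le d$) such that
\[
Fe_{i,j}=p^{\epsilon_{i,j}}e_{i+1,j},\qquad\epsilon_{i,j}=\begin{cases}0&j\le d-r_i,\\1&j>d-r_i.\end{cases}
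\]
Here $i+1$ stands for $\phi\circ i$. In this case $FD_\sigma+VD_{\phi\tau}$ has colength $m$ in $D_\tau$, so it is the only choice for $D'_\tau$. Its dual is $F^{-1}D_{\phi\bar\tau}\cap V^{-1}D_{\bar\sigma}$. Computing these two lattices, we find that the modification replaces
\begin{equation}\label{eq:basis}
e_{i,j}\quad\text{by}\quad p^{\epsilon_{i-1,j}-\epsilon_{i,j}}e_{i,j}\qquad\text{for }i\in\{\tau,\bar\tau\}.
\end{equation}
This interchanges $\epsilon_{i-1,j}$ and $\epsilon_{i,j}$. The new point is therefore $\mu$-ordinary for $s_\tau r$. By symmetry, the two $\mu$-ordinary loci have the same preimage in $Y_{\tau,m}(r)$. By Theorem \ref{thm:quotient}, this preimage maps to each of them by a universal homeomorphism. This gives the isomorphism of perfections.

The Coxeter relations may be checked on $k$-points. Each relation involves at most two generators, and only one if $f=2$. By \eqref{eq:basis}, its two sides permute the exponents $\epsilon_{i,j}$ in the same way. In each Frobenius orbit there is an index $i$ which is not involved, and both sides leave the vectors $e_{i,j}$ alone. These vectors and the exponents determine the whole basis. So the two sides produce the same lattice.
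\end{proof}

If $\fp$ splits in $K$, the $s_\tau$ generate all the permutations of $\sI_\fP$. We obtain the following.

\begin{cor}
Suppose that the primes of $L$ above $p$ split in $K$, and that $r$ and $r'$ take the same values on each $\sI_\fP$, counted with multiplicity. Then the perfections of $M_r$ and $M_{r'}$ are birational.
\end{cor}

\subsection{A converse}

Put $N_r(\fP,j)=\#\{\tau\in\sI_\fP\mid r_\tau=j\}$. These numbers are invariant under the groups $\mathcal W_\fp$. A birational map of perfections becomes an ordinary dominant rational map after composition with a power of Frobenius, so the next theorem applies to it. No compatibility with Hecke correspondences is assumed.

\begin{thm}\label{thm:rigid}
Let $d\ge3$, and let $r,r'\in\sR$ both take the value $0$. Assume that $\sum_{\{\tau,\bar\tau\}}\min(r_\tau,r_{\bar\tau})\ge2$ and $n_{r'}>0$. Suppose that there is a dominant rational map $\theta$ from a component $X$ of $M_r$ to a component $X'$ of $M_{r'}$. Then there is $\gamma\in\mathrm{Aut}(K)$ such that
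\[
N_{r'}(\fP,j)=N_r(\gamma\fP,j)\qquad\text{for all }\fP\mid p\text{ and }0<j<d .
\]
\end{thm}

\begin{proof}
Since both signatures have a definite place, the integral models are smooth and proper \cite[\S5.3.3]{Lan}. So $\pi_1(X)$ is a quotient of the profinite completion of an arithmetic subgroup $\Gamma$ of a special unitary group over $L$, of real rank at least $2$. Let $X_0$ be the domain of definition of $\theta$. Its complement has codimension at least $2$, so $\pi_1(X_0)=\pi_1(X)$ by purity. The image of $\pi_1(X_0)$ in $\pi_1(X')$ is open.

Fix $\ell\ne p$ and an embedding $\bar\Q\subset\bar\Q_\ell$. For $\alpha\in\sI$, the $\alpha$-part of the Tate module gives a projective representation $\varrho_\alpha$ of $\pi_1(X)$ in $PGL_d(\bar\Q_\ell)$. In the same way we get $\varrho'_\alpha$ on $X'$. By Borel's density theorem, $\varrho'_\alpha$ has Zariski dense image. For $\alpha\ne\beta$, the Zariski closure of the image of $(\varrho'_\alpha,\varrho'_\beta)$ is the graph of duality if $\beta=\bar\alpha$, and is $PGL_d^2$ otherwise. These groups are connected, so the same holds after pull-back by $\theta$.

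Fix $\beta\in\sI$. Margulis' superrigidity theorem \cite[Ch.\ VIII, Theorem B]{Ma} says that a homomorphism from $\Gamma$ to $PGL_d(\bar\Q_\ell)$ with Zariski dense image is induced by an embedding of $L$, followed by a homomorphism of algebraic groups. Hence $\theta^*\varrho'_\beta$ is conjugate to $\varrho_\alpha$ for some $\alpha$, and we may assume that they are equal. Descend everything to a finite field. The two representations of the arithmetic fundamental group of $X_0$ agree on a normal subgroup whose image has trivial centralizer, so they agree everywhere.

For a closed point $x$ of $X_0$, let $\chi_x,\chi'_x\in K[T]$ be the $K$-linear characteristic polynomials of Frobenius on the abelian varieties at $x$ and $\theta(x)$, both taken over the residue field of $x$. Write $\chi\sim\chi'$ if the roots of the two polynomials are proportional. We have shown that $\alpha\chi_x\sim\beta\chi'_x$ for all $x$. If $g\in\mathrm{Gal}(\bar\Q/\Q)$ fixes $\alpha$, it follows that $g\beta\chi'_x\sim\beta\chi'_x$ for all $x$. The relation $\sim$ defines a closed subset of $PGL_d^2$. By Chebotarev's theorem, it contains the image of $\theta^*(\varrho'_{g\beta},\varrho'_\beta)$. Since $d\ge3$, it does not contain the graph of duality, and so $g\beta=\beta$. Therefore $\beta=\alpha\circ\gamma$ for some $\gamma\in\mathrm{Aut}(K)$, and $\chi_x\sim\gamma\chi'_x$.

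Thus the slopes of the $\gamma\fP$-divisible group at $x$ and those of the $\fP$-divisible group at $\theta(x)$ differ by a constant. Choose $x$ so that both points are $\mu$-ordinary. The $\mu$-ordinary slopes at $\fP$ for signature $r$ are
\[
\lambda_j=\frac1{|\sI_\fP|}\sum_{i\in\sI_\fP}\epsilon_{i,j},\qquad\text{so that}\qquad\lambda_{j+1}-\lambda_j=\frac{N_r(\fP,d-j)}{|\sI_\fP|}.
\]
Comparing these differences proves the theorem.
\end{proof}

\section{The algebra of correspondences}

\subsection{The main theorem}

\subsubsection{Correspondences}
Let $X,X'$ be smooth varieties of dimensions $n\equiv n'\pmod2$. Put
\[
\Corr(X,X')=\varinjlim_Z\mathrm{CH}_{(n+n')/2}(Z),
\]
where $Z$ runs over the closed subsets of $X\times X'$ which are proper over both factors. Refined intersection products define an associative composition, written from right to left \cite[\S8.1, \S16.1]{Fu}. A correspondence induces maps on Chow groups and on $\Z_\ell$-cohomology for $\ell\ne p$. It raises the codimension by $(n'-n)/2$, and the cohomological degree by $n'-n$. If the varieties are projective, it induces a morphism of Chow motives with the same Tate twist.

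Let $\tau$ be movable. By Proposition \ref{prop:modify}, $Y_{\tau,m}(r)$ has projective maps to both $M_r$ and $M_{r'}$. We have $n_{r'}=n_r+2m(r_\sigma-r_\tau-m)$. So its dimension is $(n_r+n_{r'})/2$, by Lemma \ref{lem:smooth}, and it defines
\[
E_\tau^{(m)}\in\Corr(M_r,M_{r'}).
\]
We use the same symbol for the sum over all $r$, an element of the ring $\mathcal C=\bigoplus_{r,r'}\Corr(M_r,M_{r'})$. Put $E_\tau=E_\tau^{(1)}$. Define elements of $\mathcal C[1/p]$ by the following formulas on the source $M_r$:
\[
x_\tau^+=(-1)^{r_\tau}E_\tau,\qquad x_\tau^-=(-1)^{r_\sigma}p^{1-d}E_{\bar\tau},\qquad h_\tau=r_\tau-r_\sigma .
\]
All of them commute with the prime-to-$p$ Hecke correspondences, because the schemes $Y_{\tau,m}$ are compatible, through either projection, with pull-back to any prime-to-$p$ level.

\begin{thm}\label{thm:loop}
Let $\tau$ be movable.

(i) The elements $x_\tau^+,h_\tau,x_\tau^-$ satisfy the relations of $\mathfrak{sl}_2$. Moreover,
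\[
E_\tau^m=(-p)^{m(m-1)/2}\,m!\,E_\tau^{(m)} .
\]

(ii) There is an invertible element in $\Corr(M_r,M_{s_\tau r})[1/p]$. It is a polynomial in the $E_\tau^{(m)}$ and the $E_{\bar\tau}^{(m)}$.

(iii) If $r_\sigma>r_\tau$, then $E_\tau\in\Corr(M_r,M_{r'})$ has a left inverse with coefficients in $\Z[1/(p\cdot d!)]$. It is a polynomial in $E_\tau$ and $E_{\bar\tau}$.

(iv) Let $\fp=\fP\bar\fP$ be split in $K$, of degree $f>1$. There is a homomorphism of Lie algebras
\[
\mathfrak{sl}_f(\Q[t,t^{-1}])\to\mathcal C\otimes\Q
\]
which sends the Chevalley generators to the $x_\tau^\pm$, $\tau\in\sI_\fP$.
\end{thm}

\subsubsection{Previous results}\label{sss:prev2}
Helm, Tian and Xiao \cite{HTX} constructed correspondences between definite unitary groups and groups of signature $(1,d-1)$, $(d-1,1)$ over a real quadratic field, and computed their intersection matrix. Xiao and Zhu \cite{XZ} attach cohomological correspondences between perfections of Shimura varieties to morphisms on the side of the dual group, by means of the geometric Satake equivalence. Van den Hove \cite{vdH} has given a motivic refinement. We expect that the consequences of Theorem \ref{thm:loop} with rational coefficients can also be extracted from these works. Here we prove exact identities between cycles on the unperfected varieties, with control of the denominators, and we use no sheaf theory.

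The idea of realizing Chevalley generators as correspondences, with an excess intersection on the diagonal, is due to Ginzburg and Nakajima (\cite[Ch.\ 4]{CG}, \cite{Na}). Its form for chains of lattices is the geometric skew Howe duality of Cautis, Kamnitzer and Licata \cite{CKL}. Our proof follows this pattern. The varieties $M_r$ carry no symplectic structure, and Frobenius pull-backs of cotangent bundles take the place of the cotangent bundles in those works.

\subsection{Preliminaries}

\subsubsection{Disjoint subgroups}
Let $\tau_1,\tau_2$ be movable, and put $\sigma_i=\phi^{-1}\tau_i$. We assume that
\begin{equation}\label{eq:hyp}
\tau_1=\tau_2,\qquad\text{or}\qquad\tau_1,\tau_2\in\sI_\fP\ \text{ with }\ \fP\ne\bar\fP .
\end{equation}
The fiber product $Y_{\tau_1,m_1}(r)\times_{M_r}Y_{\tau_2,m_2}(r)$ classifies triples $(A,H_1,H_2)$. Its \emph{disjoint locus} is the open set where $H_1\cap H_2=0$. If $\tau_1\ne\tau_2$, it is the whole fiber product.

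\begin{lem}\label{lem:disjoint}
The disjoint locus is smooth, of the expected dimension
\[
\dim Y_{\tau_1,m_1}(r)+\dim Y_{\tau_2,m_2}(r)-n_r .
\]
\end{lem}

\begin{proof}
For $\tau_1\ne\tau_2$ this is Lemma \ref{lem:smooth}. Let $\tau_1=\tau_2=\tau$, and put $m=m_1+m_2$ and $\delta=r_\sigma-r_\tau$. Disjointness means that $\cP_\sigma\to\omega_{H_1}\oplus\omega_{H_2}$ is surjective. So the locus is open in a bundle over $Y_{\tau,m}(r)$ whose fiber is a product of two Grassmannians, each of dimension $m_1m_2$. It is therefore smooth, of dimension
\[
n_r+m(\delta-m)+2m_1m_2=n_r+m_1(\delta-m_1)+m_2(\delta-m_2).\qedhere
\]
\end{proof}

\subsubsection{A ring without torsion}\label{sss:ring}
Fix a movable $\tau$. Fix also a \emph{string}, that is, a maximal set of signatures obtained from each other by moving units between $\sigma$ and $\tau$. For $r_1,r_2$ in the string, let $Z(r_1,r_2)$ be the set of pairs of $k$-points $(A_1,A_2)$ with the following property: there is a quasi-isogeny between them, respecting $\iota,\lambda,\eta$, which identifies the components of their Dieudonn\'e modules other than $\tau$ and $\bar\tau$. This relation is reflexive and transitive.

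\begin{lem}\label{lem:support}
The set $Z(r_1,r_2)$ is closed in $M_{r_1}\times M_{r_2}$ and proper over both factors. Its dimension is at most $(n_{r_1}+n_{r_2})/2$.
\end{lem}

\begin{proof}
Let $D^1,D^2$ be the Dieudonn\'e modules of such a pair, viewed in one isocrystal. By \S\ref{sss:dieu}, the lattice $D^1_{\bar\tau}\cap D^2_{\bar\tau}$ defines an $\alpha$-subgroup of $A_1$ of type $\bar\sigma$. Let $A$ be the modification of $A_1$ along it, and let $r$ be the signature of $A$. The $\tau$-component of its Dieudonn\'e module is $D^1_\tau+D^2_\tau$. So $A_i=A\star H_i$ for two disjoint $\alpha$-subgroups $H_1,H_2$ of type $\sigma$.

Thus $Z(r_1,r_2)$ is the union of the images of finitely many schemes $Y_{\tau,m_1}(r)\times_{M_r}Y_{\tau,m_2}(r)$, and each of these is proper over both $M_{r_i}$. It is also covered by the images of their disjoint loci. These have dimension $(n_{r_1}+n_{r_2})/2$, by Lemma \ref{lem:disjoint}.
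\end{proof}

It follows that
\[
\mathcal A=\bigoplus_{r_1,r_2}\mathrm{CH}_{(n_{r_1}+n_{r_2})/2}(Z(r_1,r_2))
\]
is a ring under composition, and that it is \emph{free of finite rank} over $\Z$. It maps to $\mathcal C$, and the $E_\tau^{(m)}$ and $E_{\bar\tau}^{(m)}$ along the string come from it. The next two lemmas are proved with supports. So those of their identities which involve only $\tau$ and $\bar\tau$ hold in $\mathcal A$.

\subsection{Proof of Theorem \ref{thm:loop}}

\subsubsection{Commutators}

\begin{lem}\label{lem:comm}
Assume \eqref{eq:hyp}. If $\tau_1\ne\tau_2$, then $E_{\tau_1}$ and $E_{\bar\tau_2}$ commute. If $\tau_1=\tau_2=\tau$ and $(a,b)=(r_\sigma,r_\tau)$, then on $M_r$
\[
E_{\bar\tau}E_\tau-E_\tau E_{\bar\tau}=(-1)^{a-b-1}\,p^{d-1}\,(a-b).
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:modify}, $E_{\bar\tau}$ is the transpose of $E_\tau$. The two products are therefore push-forwards of refined intersection classes on the following fiber products.
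\begin{itemize}
\item For $E_{\tau_1}E_{\bar\tau_2}$ we get the scheme $W^+$ of triples $(A,H_1,H_2)$, with $H_i$ of type $\sigma_i$ and length $1$. The source is $A\star H_2$ and the target is $A\star H_1$.
\item For $E_{\bar\tau_2}E_{\tau_1}$ we get the scheme $W^-$ of triples $(A',H'_1,H'_2)$, with $H'_i$ of type $\bar\sigma_i$ and length $1$. The source is $A'\star H_1'$ and the target is $A'\star H'_2$.
\end{itemize}

\emph{The disjoint loci.} We claim that the disjoint loci $W^\pm_\circ$ are isomorphic, compatibly with source and target. Take a triple $(A,H_1,H_2)$ in $W_\circ^+$. Let $B\to A$ be the isogeny attached to $H_1$ in the proof of Proposition \ref{prop:modify}. By \eqref{eq:hyp}, the sets $\{\sigma_2,\tau_2\}$ and $\{\bar\sigma_1,\bar\tau_1\}$ are disjoint. So $H_2$ lifts uniquely to an $\alpha$-subgroup of $B$ of type $\sigma_2$, as in that proof. This lift is disjoint from $\tilde H_1$, so it embeds in $A\star H_1$. In the same way $H_1$ embeds in $A\star H_2$.

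On $k$-points we have $(A\star H_1)\star H_2=(A\star H_2)\star H_1$. Indeed, by \S\ref{sss:dieu} both are obtained by intersecting the two modified lattices at $\tau_1$ and $\tau_2$, and dualizing at $\bar\tau_1$ and $\bar\tau_2$. As $W_\circ^+$ is reduced, the two sides agree as morphisms. Call their common value $A'$, and let $H'_i\subset A'$ be the subgroup which undoes the modification along $H_i$. This defines $W^+_\circ\to W^-_\circ$. The same construction for $\bar\tau_1,\bar\tau_2$ gives a morphism in the other direction. The two are inverse to each other on $k$-points, hence as morphisms. This proves the claim.

By Lemma \ref{lem:disjoint}, the refined classes restrict to the fundamental classes of $W_\circ^\pm$. This settles the case $\tau_1\ne\tau_2$. If $\tau_1=\tau_2$, the complement of $W_\circ^\pm$ is the locus where the two subgroups coincide, and it maps to the diagonal of $M_r\times M_r$. So the commutator is a cycle of dimension $n_r$ supported on the diagonal. To find its multiplicities, it is enough to compute the degree of each product over the source $M_r$.

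\emph{The degrees.} Let $Y=Y_{\tau,1}(r)$, with its projections $\pi_1$ to $M_r$ and $\pi_2$ to $M_{r'}$. The degree of $E_{\bar\tau}E_\tau$ is $\pi_{1*}\pi_2^*\pi_{2*}[Y]\in\mathrm{CH}^0(M_r)$. The class $\pi_{2*}[Y]$ has codimension $\nu=a-b-1$, so the degree is zero if $a\le b$.

Suppose that $a>b$. The bundles $\cQ'_\sigma$ and $\cQ'_\tau$ on $M_{r'}$ have ranks $d-a+1$ and $d-b-1$. By \eqref{eq:Ydual}, $Y$ is the preimage of the zero scheme of $\cO(-1)\to\cQ'_\tau$ under the relative Frobenius $\mathbb P(\cQ'_\sigma)\to\mathbb P(\cQ'^{(p)}_\sigma)$. The latter is finite flat of degree $p^{d-a}$. Pushing forward the top Chern class of $\cO(1)\otimes\cQ'_\tau$, we get
\[
\pi_{2*}[Y]=p^{d-a}\,c_\nu\big(\cQ'_\tau-\cQ'^{(p)}_\sigma\big).
\]
By \eqref{eq:conj} and \eqref{eq:newP}, in the Grothendieck group of $Y$ we have
\[
\cQ'_\tau-\cQ'^{(p)}_\sigma=\cP'^{(p)}_\sigma-\cP'_\tau=\cP_\sigma^{(p)}-\cP_\tau-2\cL^{(p)} .
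\]
On the other side, $Y$ is the zero scheme of the transversal section \eqref{eq:Y} of $\cP_\tau^\vee\otimes\cL^{(p)}$ on a $\mathbb P^{a-1}$-bundle over $M_r$. Chern classes coming from $M_r$ do not contribute to a degree. With $\zeta=c_1(\cL)$, the degree is therefore
\[
p^{d-a}\int_{\mathbb P^{a-1}}\frac{(p\zeta)^b}{(1+p\zeta)^2}=p^{d-a}\,p^b\,(-p)^\nu(\nu+1)=(-1)^{a-b-1}p^{d-1}(a-b).
\]

Replacing $\tau$ by $\bar\tau$ replaces $(a,b)$ by $(d-a,d-b)$. So $E_\tau E_{\bar\tau}$ has degree $(-1)^{a-b-1}p^{d-1}(b-a)$ if $b>a$, and degree zero otherwise. In every case the difference of the two degrees is as stated.
\end{proof}

\begin{rem*}
For $d=2$ and $(a,b)=(2,0)$ the lemma gives $E_{\bar\tau}E_\tau=-2p$. This is the familiar self-intersection number of a supersingular line on a Hilbert modular surface at an inert prime.
\end{rem*}

\subsubsection{Divided powers}

\begin{lem}\label{lem:div}
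We have $E_\tau E_\tau^{(m)}=(-p)^m(m+1)\,E_\tau^{(m+1)}$.
\end{lem}

\begin{proof}
Over $Y_{\tau,m}(r)$, consider the projective bundle of rank one quotients $\cP'_\sigma\to\cL_1$. The composite is the push-forward of the localized top Chern class of $\Hom(\cP'_\tau,\cL_1^{(p)})$, with respect to the section induced by $V$. By \eqref{eq:newP}, the map $V:\cP'_\tau\to\cP'^{(p)}_\sigma$ factors through $\cP_\tau$. So the section lies in the sub-bundle $\Hom(\cP_\tau,\cL_1^{(p)})$, and the quotient bundle is $\Hom(\cL,\cL_1)^{(p)}$.

Let $\cL^+$ be the quotient of $\cP_\sigma$ by the kernel of $\cP'_\sigma\to\cL_1$. It is an extension of $\cL$ by $\cL_1$. The section vanishes exactly where $\cL^+$ satisfies \eqref{eq:Y}. Its zero scheme is thus the bundle $\mathbb P(\cL^+)$ of lines $\cL_1\subset\cL^+$ over $Y_{\tau,m+1}(r)$. By Lemma \ref{lem:smooth}, this is smooth of codimension $r_\tau$, the rank of the sub-bundle. Hence the localized class is the top Chern class of $\Hom(\cL,\cL_1)^{(p)}$ on $\mathbb P(\cL^+)$.

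Now $\Hom(\cL,\cL_1)$ is the relative cotangent bundle of $\mathbb P(\cL^+)$, whose fibers are copies of $\mathbb P^m$. So the class pushes forward to $p^m(-1)^m(m+1)$ times the class of $Y_{\tau,m+1}(r)$. Finally, \S\ref{sss:dieu} shows that the two successive modifications agree with the one along $\cL^+$.
\end{proof}

\subsubsection{End of the proof}
(i) The correspondence $x_\tau^\pm$ changes $r_\tau-r_\sigma$ by $\pm2$, so $[h_\tau,x_\tau^\pm]=\pm2x_\tau^\pm$. On $M_r$, the normalizing signs contribute $(-1)^{a+b-1}$ to each of $x_\tau^+x_\tau^-$ and $x_\tau^-x_\tau^+$. By Lemma \ref{lem:comm}, $[x_\tau^+,x_\tau^-]=b-a=h_\tau$. The formula for $E_\tau^m$ follows from Lemma \ref{lem:div} by induction.

(ii) Work in the ring $\mathcal A$ of the string through $r$, and drop the index $\tau$. As $\mathcal A$ is free, $\mathcal A[1/p]$ is a subring of $\mathcal A\otimes\Q$. The elements $x^\pm$ are nilpotent. By (i), applied to $\tau$ and to $\bar\tau$, their divided powers lie in $\mathcal A[1/p]$. Therefore
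\[
u=\exp(x^+)\exp(-x^-)\exp(x^+)
\]
is a unit of $\mathcal A[1/p]$. The relations of $\mathfrak{sl}_2$ give $uhu^{-1}=-h$. A signature in the string is determined by the value of $h$ on it. So $u$ restricts to an invertible correspondence from $M_r$ to $M_{s_\tau r}$.

(iii) Let $1_r\in\mathcal A$ be the diagonal of $M_r$. Under left multiplication, $\mathcal A\otimes\Q$ is a finite dimensional representation of $\mathfrak{sl}_2$. Its highest weights $n$ are at most $d$, and $1_r$ has weight $r_\tau-r_\sigma<0$. On a space of negative weight, $x^-x^+$ is diagonalizable, and its eigenvalues have the form $j(n+1-j)$ with $1\le j\le n$. So $x^-x^+1_r$ satisfies a monic polynomial over $\Z$ whose constant term is invertible in $\Z[1/d!]$. This identity holds in $\mathcal A[1/p]$, because $\mathcal A$ is free. It gives the required left inverse.

(iv) Identify $\sI_\fP$ with $\Z/f\Z$. The correspondence $x_j^\pm$ changes $(r_{j-1},r_j)$ by $(\mp1,\pm1)$. Hence $[h_i,x_j^\pm]=\pm a_{ij}x_j^\pm$, where $(a_{ij})$ is the Cartan matrix of type $\tilde A_{f-1}$.

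Let $i\ne j$. Then $x_j^-$ changes the parity of $r_i$ if and only if $j=i+1$. Under the same condition, and only then, $x_i^+$ changes the parity of $r_{j-1}$. So the normalizing signs of $x_i^+x_j^-$ and $x_j^-x_i^+$ agree, and Lemma \ref{lem:comm} gives $[x_i^+,x_j^-]=0$.

For the adjoint action of the $i$-th copy of $\mathfrak{sl}_2$, the element $x_j^+$ is thus a lowest weight vector of weight $a_{ij}$. Since $\mathrm{ad}\,x_i^+$ is nilpotent, it follows that $(\mathrm{ad}\,x_i^+)^{1-a_{ij}}x_j^+=0$. The same argument applies to the $x_i^-$. We have now checked the defining relations of the derived affine Kac--Moody algebra of type $\tilde A_{f-1}$ \cite[Theorem 9.11]{Ka}. Its central element $\sum_ih_i$ acts by zero, and the quotient by this element is the loop algebra \cite[Theorem 7.4]{Ka}. \qed

\subsection{Consequences}

\subsubsection{Motives in characteristic $p$}

\begin{cor}\label{cor:motives}
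(i) If $r'\in\mathcal W_\fp\cdot r$, then $\mathrm{CH}^*(M_r)[1/p]\simeq\mathrm{CH}^*(M_{r'})[1/p]$, and $H^*(M_r,\Z_\ell)\simeq H^*(M_{r'},\Z_\ell)$ for every $\ell\ne p$. If the varieties are projective, their Chow motives with coefficients in $\Z[1/p]$ are isomorphic.

(ii) Suppose that $r$ and $r'$ differ only above a split prime $\fp=\fP\bar\fP$. Suppose that $(r_\tau)_{\tau\in\sI_\fP}$ and $(r'_\tau)_{\tau\in\sI_\fP}$, arranged in decreasing order, are partitions of the same number, and that the first dominates the second. Then $M_r$ is a direct factor of $M_{r'}$ in the category of correspondences with coefficients in $\Z[1/(p\cdot d!)]$.

All the maps commute with the prime-to-$p$ Hecke operators.
\end{cor}

\begin{proof}
Part (i) follows from Theorem \ref{thm:loop}(ii). In (ii), one passes from $r$ to $r'$ by repeatedly moving one unit from a larger entry to a smaller one. By (i) we may permute the entries first, so that these two sit at $\sigma$ and $\tau$. Now apply Theorem \ref{thm:loop}(iii).
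\end{proof}

\subsubsection{Cohomology in characteristic $0$}
Let $Sh_r$ be the complex points of the moduli problem of signature $r$ and level $U$. Here $p$ is no longer fixed, and $\sigma,\tau$ are \emph{any} two embeddings of $K$ with different restrictions to $L$.

\begin{cor}\label{cor:char0}
Let $r'$ be obtained from $r\in\sR$ by moving $m$ units from $\sigma$ to $\tau$, where $0\le m\le r_\sigma-r_\tau$.

(i) If $m=r_\sigma-r_\tau$, then $H^i(Sh_r,\Z_\ell)\simeq H^i(Sh_{r'},\Z_\ell)$ for every $i$ and every prime $\ell$. In particular, $Sh_r$ and $Sh_{r'}$ have isomorphic integral cohomology groups.

(ii) For every prime $\ell>d$, the group $H^i(Sh_r,\Z_\ell)$ is a direct summand of $H^{i+n_{r'}-n_r}(Sh_{r'},\Z_\ell)$.

The maps commute with the Hecke operators away from one auxiliary prime, which can be chosen outside any finite set.
\end{cor}

\begin{proof}
The Galois group acts transitively on $\sI$. By Chebotarev's theorem, there are infinitely many good primes $p\ne\ell$ with an embedding $\bar\Q\to\bar\Q_p$ for which $\phi\sigma=\tau$. For such a prime $\tau$ is movable. The integral models have smooth compactifications whose boundary is a relative normal crossings divisor \cite[Theorem 6.4.1.1]{Lan}. So specialization identifies the $\Z_\ell$-cohomology of $Sh_r$ with that of $M_r$, compatibly with the prime-to-$p$ Hecke operators.

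Part (i) now follows from Theorem \ref{thm:loop}(ii). In (ii), part (i) allows us to replace $m$ by $r_\sigma-r_\tau-m$. We may therefore assume that $2m\le r_\sigma-r_\tau$, and apply Theorem \ref{thm:loop}(iii) $m$ times.
\end{proof}

\end{document}
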